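\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2.1}
\newtheorem*{thmC}{Theorem 2.2}
\newtheorem*{lemA}{Lemma 3a}
\newtheorem*{lemB}{Lemma 3b}
\newtheorem*{lemC}{Lemma 3c}
\newtheorem*{lemD}{Lemma 4.1}
\newtheorem*{lemE}{Lemma 4.2}
\newtheorem*{lemF}{Lemma 4.3}
\newtheorem*{lemG}{Lemma 5.1}
\newtheorem*{lemH}{Lemma 5.2}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Manin's Conjecture for Cubic Threefolds of Norm Form Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the rational points of bounded height on the cubic threefold $\N_{K/\Q}(x)=F(y_1,y_2)$, where $K$ is any non-Galois cubic field and $F$ is any binary cubic form irreducible over $K$. We prove the asymptotic formula predicted by Manin, with no condition on the class group or the units of $K$. The leading constant is explicit, and it is the product of the local densities whenever $\disc(K)\disc(F)$ is not a square. The main step is an asymptotic formula for the number of ideals of $K$ whose norm is a value of $F$.
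\end{abstract}

\section{Introduction}
This paper concerns the cubic equation in five variables
\begin{equation}
\N_{K/\Q}(x_1\omega_1+x_2\omega_2+x_3\omega_3)=F(y_1,y_2), \label{X}
\end{equation}
where $\omega_1,\omega_2,\omega_3$ are linearly independent integers of a cubic field $K$ and $F$ is an integral binary cubic form. It defines a threefold $X\subset\mathbb{P}^4$. Fix a norm $\|\cdot\|$ on $\R^5$. The height of a rational point is the norm of a primitive integer vector representing it, and $\mathcal N(B)$ denotes the number of points of $X(\Q)$ of height at most $B$.

Up to questions of ideal classes and units, $\mathcal N(B)$ is governed by the sum
\begin{equation}
\sum_{|y|\leqslant B} r(|F(y)|), \label{rsum}
\end{equation}
where $r(n)$ is the number of ideals of $K$ of norm $n$. We have $r(n)=\sum_{de=n}\lambda(d)$, and when $K$ is not Galois the $\lambda(d)$ are the Hecke eigenvalues of a dihedral cusp form. In (\ref{rsum}) the product $de$ has size $B^3$. Lattice point counting handles $d$ slightly below $B^2$. The boundedness of cusp forms over the field generated by a root of $F$ handles $e$ slightly below $B$. These two ranges just fail to meet. In the gap we give up all cancellation and apply an upper-bound sieve to $|\lambda|$. This is enough, because $|\lambda(p)|$ has mean value $2/3$. A second use of absolute values disposes of the ideal classes and the units. The outcome is the following theorem.

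\begin{thmA}
Let $K$ be a non-Galois cubic field and let $F$ be irreducible over $K$. Then
\begin{equation*}
\mathcal N(B)=(c+o(1))B^2\qquad\text{as } B\to\infty,
\end{equation*}
where $c$ is given by \textnormal{(\ref{const})} below, and $c>0$ if $X(\Q)\neq\emptyset$. If $\disc(K)\disc(F)$ is not a square, then $c=\frac12\sigma_\infty\prod_p\sigma_p$ is the product of the local densities.
\end{thmA}

\begin{remark}
An example with $c=\frac12\sigma_\infty\prod_p\sigma_p>0$ is
\begin{equation*}
x_1^3+2x_2^3+4x_3^3-6x_1x_2x_3=y_1^3-y_1y_2^2-y_2^3 .
\end{equation*}
\end{remark}

\begin{remark}
All rational points are counted, and no thin set is removed. Theorem 2.2 also describes their distribution at the real and $p$-adic places.
\end{remark}

\begin{remark}
Both hypotheses are used. For cyclic $K$ the mean value of $|\lambda(p)|$ is $4/3$, and our treatment of the gap fails. If $F$ is irreducible over $\Q$ but has a root in $K$, the conjecture predicts an extra power of $\log B$. We do not treat these cases, nor forms $F$ reducible over $\Q$.
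\end{remark}

\subsection{Local densities and Hecke characters}
Let $\theta$ be a root of $F(t,1)$ and put
\begin{equation*}
L=\Q(\theta),\qquad E=KL,\qquad \ell(y)=y_1-\theta y_2,\qquad a_0=F(1,0),
\end{equation*}
so that $F(y)=a_0\N_{L/\Q}\ell(y)$. By hypothesis $[E:\Q]=9$. If $M$ is the Galois closure of $K$, then $L\not\subset M$, so $\mathrm{Gal}(ML/L)\cong S_3$. We identify $(x_1,x_2,x_3)$ with $x=\sum x_i\omega_i$, and write $\N=\N_{K/\Q}$ and $z=(x,y)$. For a place $v$ of $\Q$ let
\begin{equation*}
V_v=\{z\in\Q_v^5:\ \N x=F(y)\neq0\},
\end{equation*}
with the Leray measure $d\mu_v=dz/d(\N x-F(y))$.

All Hecke characters will be unitary. We call a Hecke character $\psi$ of $K$ \textit{special} if
\begin{equation}
\psi\circ\N_{E/K}=\xi\circ\N_{E/L} \label{special}
\end{equation}
for some Hecke character $\xi$ of $L$. Such a $\xi$ is unique, since $E/L$ has no non-trivial abelian subextension. Every $\chi\circ\N$, with $\chi$ a Hecke character of $\Q$, is special. Let $\Xi$ be the group of special characters modulo these. Lemma 5.1 shows that $\Xi$ has order $1$ or $3$, and that it is trivial unless $\disc(K)\disc(F)$ is a square. We fix a representative of each class, taking $1$ for the trivial class.

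For special $\psi$ put $\kappa_{\psi,v}(z)=\psi_v(x)\overline{\xi_v(\ell(y))}$ and
\begin{equation*}
\sigma_\infty(\psi)=\int_{z\in V_\infty,\ \|z\|\leqslant1}\kappa_{\psi,\infty}\,d\mu_\infty,\qquad
\sigma_p(\psi)=\int_{V_p\cap(\Z_p^5\setminus p\Z_p^5)}\kappa_{\psi,p}\,d\mu_p .
\end{equation*}
The local densities are $\sigma_v=\sigma_v(1)$, and the constant in Theorem 1 is
\begin{equation}
c=\frac12\sum_{\psi\in\Xi}\sigma_\infty(\psi)\prod_p\sigma_p(\psi). \label{const}
\end{equation}
Products over primes are taken in increasing order. Convergence is proved in \S2.3.

\subsection{Manin's conjecture}
The threefold $X$ has three conjugate singular points of type $D_4$, and its anticanonical class is $\OO(2)$. Over $\overline{\Q}$ its divisor class group is generated by the nine planes on which a linear factor of $\N x$ and a linear factor of $F$ both vanish. The Galois group permutes these planes transitively, so the class group over $\Q$ has rank one. The conjecture of Manin [F-M-T], in the form given for singular varieties by Batyrev and Tschinkel [B-T], therefore predicts $\mathcal N(B)\sim cB^2$ with $c>0$ if $X(\Q)\neq\emptyset$. The description of such constants by local densities is due to Peyre [Pe].

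The qualitative theory is due to Colliot-Th\'el\`ene and Salberger [C-S]. They proved that $X$ satisfies the Hasse principle, and that the Brauer--Manin obstruction is the only one to weak approximation on its smooth locus. Asymptotic formulas for cubic hypersurfaces in few variables are known in special cases, such as the Segre cubic [Br] and the fourfolds studied in [B-B-S] and [B-M-W]. To our knowledge none was known for the threefolds of Theorem 1.

The closest analogues are the Ch\^atelet surfaces, where the norm is quadratic and the binary form is quartic. The first case of Manin's conjecture for these was proved in [B-B-P], and Woo [Wo] has treated them all. Following Heath-Brown [HB], she bounds the contribution of Hecke characters by taking absolute values and sieving. This is the method which Holowinsky [Ho] applied to shifted convolution sums, and it rests on the observation [E-M-S] that Hecke eigenvalues are smaller than $1$ on average. We use it in Lemmas 3c and 4.2.

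\subsection{Obstacles due to the field $K$}
Greaves [Gr] and Daniel [Da] evaluated divisor sums over binary cubic and quartic forms by counting lattice points, which works for moduli almost as large as $B^2$. When $K$ is cyclic one has $r=1*\chi*\bar\chi$, and the two smaller factors in $F(y)=d_1d_2d_3$ have product $O(B^2)$. Lartaux [La] evaluated (\ref{rsum}) in this case, using a twisted version of Hooley's $\Delta$-function.

When $K$ is not Galois, $\lambda$ is not a convolution of characters. The range $B^2<d<B^3$ then requires cancellation in sums of $\lambda(F(y)/e)$, for $e$ almost as large as $B$. We obtain it in \S4.3 by viewing these numbers as Fourier coefficients of a cusp form over $L$, indexed by the additive subgroup $\ell(\Z^2)$. Wilton's argument [Wi] then gives exactly the range of $e$ that we need.

Throughout, implied constants may depend on $K$, $F$, the $\omega_i$, the norm $\|\cdot\|$, and any set of places or test function that has been fixed. We write $\tau$ for the divisor function.

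\section{Proof of Theorem 1}
We state the evaluation of (\ref{rsum}), deduce that the solutions of (\ref{X}) are equidistributed, and then count them. The results quoted from \S\S3--5 do not depend on \S2.2 or \S2.3.

\subsection{Localization}
Let $S$ be a finite set of places of $\Q$ which contains $\infty$ and all primes dividing $6a_0\disc(F)\disc(\omega_1,\omega_2,\omega_3)$. We take $S$ so large that the ring $\OO_{K,S}$ of $S$-integers of $K$ is principal and the representatives of $\Xi$ are unramified outside $S$. Put $\Q_S=\prod_{v\in S}\Q_v$, $K_S=K\otimes\Q_S$ and $L_S=L\otimes\Q_S$. Division of an element of these rings by $B$ affects only the archimedean components.

For a non-zero $S$-integer $n$, let $n^\flat$ be the part of $|n|$ prime to $S$. Call $y\in\Z^2$ \textit{$S$-primitive} if no prime outside $S$ divides it, and let $\sum^*$ denote a sum over such $y$. Put
\begin{equation*}
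\mathcal U=\Big\{y\in\R^2\times\prod_{p\in S}\Z_p^2:\ F(y)\in\Q_S^\times\Big\},\qquad
s_p=\int_{\Z_p^2\setminus p\Z_p^2}r\big(p^{v_p(F(y))}\big)\,dy .
\end{equation*}
In \S3 we prove the following.

\begin{thmB}
The product $\mathfrak S_S=\prod_{p\notin S}s_p$ converges to a positive number, and for $w\in C_c(\mathcal U)$ we have
\begin{equation*}
\sumstar_y w(y/B)\,r(F(y)^\flat)=\Big(\mathfrak S_S\int_{\mathcal U}w(y)\,dy+o(1)\Big)B^2 .
\end{equation*}
\end{thmB}

\subsection{Equidistribution of the solutions}
Let $V_S=\{(x,y)\in K_S^\times\times\mathcal U:\N x=F(y)\}$, with the measure $\mu_S=\prod_{v\in S}\mu_v$, and put $\kappa_\psi=\prod_{v\in S}\kappa_{\psi,v}$. For $p\notin S$ let $V_p^*$ be the set of $z\in V_p\cap\Z_p^5$ with $p\nmid y$. Write $L(s,\lambda)=\zeta_K(s)/\zeta(s)$. A superscript $S$ on an Euler product removes the factors in $S$.

Let $p\notin S$ and $0\neq n\in\Z_p$. The norm is surjective on units at $p$. Hence the integral solutions of $\N x=n$ form $r(p^{v_p(n)})$ orbits under the units of norm one. Each orbit has Leray measure
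\begin{equation*}
\mathrm{vol}((\OO_K\otimes\Z_p)^\times)/\mathrm{vol}(\Z_p^\times)=L_p(1,\lambda)^{-1}.
\end{equation*}
Therefore
\begin{equation}
\mu_p(V_p^*)=\frac{s_p}{L_p(1,\lambda)},\qquad \prod_{p\notin S}\mu_p(V_p^*)=\frac{\mathfrak S_S}{L^S(1,\lambda)} . \label{localvol}
\end{equation}

\begin{thmC}
For $\Phi\in C_c(V_S)$ we have
\begin{equation*}
\lim_{B\to\infty}\frac1{B^2}\sumstar_y\sum_{\substack{x\in\OO_{K,S}\\ \N x=F(y)}}\Phi(z/B)
=\prod_{p\notin S}\mu_p(V_p^*)\sum_{\psi\in\Xi}\int_{V_S}\Phi\,\kappa_\psi\,d\mu_S .
\end{equation*}
\end{thmC}

\begin{proof}
Let $\mathcal C=K_S^\times/\OO_{K,S}^\times$. Since $\OO_{K,S}$ is principal, the characters of $\mathcal C$ are the $S$-components $\psi_S$ of the Hecke characters unramified outside $S$. The norm $\mathcal C\to\Q_S^\times/\Z_S^\times$ has compact kernel $H$. It is surjective by class field theory, because $K$ is not Galois. Thus
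\begin{equation*}
\mathcal Z=\{(x,y)\in\mathcal C\times\mathcal U:\ \N x\in F(y)\Z_S^\times\}
\end{equation*}
maps properly onto $\mathcal U$, and its fibres are cosets of $H$. Let $m$ be the measure on $\mathcal Z$ given by $dy$ on the base and the invariant probability measure on each fibre. Let $m_B$ put mass $B^{-2}$ at $(x/B,y/B)$, for each $S$-primitive $y$ and each ideal $x\OO_{K,S}$ of norm $F(y)^\flat$. We claim that
\begin{equation}
m_B\longrightarrow\mathfrak S_S\Big(\sum_{\psi\in\Xi}\overline{\kappa_\psi}\Big)m \label{weak}
\end{equation}
against all functions in $C_c(\mathcal Z)$.

By Theorem 2.1 the $m_B$ are uniformly bounded on compact sets. By the Stone--Weierstrass theorem it suffices to test (\ref{weak}) on the functions $\psi_S(x)w(y)$ with $w\in C_c(\mathcal U)$. For $n$ prime to $S$, let $r_\psi(n)$ be the sum of $\psi_S(x)$ over the ideals $x\OO_{K,S}$ of norm $n$.

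Suppose that $\psi$ is not special. The integral against $m_B$ is at most
\begin{equation*}
B^{-2}\sumstar_y|w(y/B)\,r_\psi(F(y)^\flat)|,
\end{equation*}
which tends to zero by Lemma 4.2. The right side of (\ref{weak}) also gives zero, by orthogonality on $H$, since the characters trivial on $H$ are those of the form $\chi\circ\N$.

Suppose that $\psi$ is special, with $\xi$ as in (\ref{special}). Lemma 5.1 and the product formula give $\psi_S(x/B)=\xi_S(\ell(y)/B)$ at every point charged by $m_B$. By Theorem 2.1 the integral against $m_B$ tends to $\mathfrak S_S\int w(y)\xi_S(\ell(y))\,dy$. Write $\psi=\psi'\cdot(\chi\circ\N)$, where $\psi'$ is one of our representatives and corresponds to $\xi'$. On the right side of (\ref{weak}) only $\psi'$ contributes. Since $a_0$ is an $S$-unit, its contribution on the fibre over $y$ is $\chi_S(F(y))\xi'_S(\ell(y))=\xi_S(\ell(y))$. This proves (\ref{weak}).

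It remains to unfold. The group $\Z_S^\times$ is discrete in $\Q_S^\times$, so $V_S$ is open and closed in the preimage of $\mathcal Z$ in $K_S^\times\times\mathcal U$. Extend $\Phi$ by zero to that preimage and apply (\ref{weak}) to $\sum_{\epsilon\in\OO_{K,S}^\times}\Phi(\epsilon x,y)$. The left side is the sum in the theorem.

On the right side, the Leray measure on $\{\N x=n\}$ is the quotient of the Haar measures $dx/|\N x|_S$ and $dn/|n|_S$. The lattices $\OO_{K,S}=\Z_S^3$ and $\Z_S$ have covolume one. By the class number formula [Ta], the part of $\mathcal C$ where $1\leqslant|\N x|_S\leqslant R$ has volume $\mathrm{Res}_{s=1}\zeta_K^S(s)\log R$, and the analogous statement holds for $\Q$. So $H$ has Leray volume $L^S(1,\lambda)$, and $m$ unfolds to $\mu_S/L^S(1,\lambda)$. Finally, $\kappa_\psi$ depends only on the class of $\psi$ in $\Xi$, so $\sum\overline{\kappa_\psi}=\sum\kappa_\psi$. The theorem follows from (\ref{localvol}).
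\end{proof}

\subsection{Concluding Theorem 1}
For $x$ in a fixed bounded set, the fibre $\N x=n$ has Leray measure $O((1+|\log|n|_v|)^2)$, because the norm one torus has rank at most two. Hence the integrals $\sigma_v(\psi)$ converge absolutely.

Let $p\notin S$. We have $\kappa_{\psi,p}=1$ on $V_p^*$ by Lemma 5.1. The orbit count preceding (\ref{localvol}) shows that the integral points with $p\mid y$ have measure
\begin{equation*}
\ll p^{-2}\int_{\Z_p^2}(4+v_p(F(y)))^2\,dy\ll p^{-2}.
\end{equation*}
Thus $\sigma_p(\psi)=\mu_p(V_p^*)+O(p^{-2})$, and the products in (\ref{const}) converge.

Let $\varepsilon>0$, take $G$ as in Lemma 5.2, and let $S=\{\infty\}\cup\{p\leqslant P\}$ with $P\geqslant G$ large. For $\delta>0$ let $\mathcal R_\delta\subset V_S$ be the compact set on which
\begin{equation*}
\|z_\infty\|\leqslant1,\qquad z_p\in\Z_p^5\setminus p\Z_p^5\quad(p\in S),\qquad |F(y)|_v\geqslant\delta\quad(v\in S).
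\end{equation*}
Its boundary has measure zero by homogeneity, so Theorem 2.2 applies to its characteristic function. The solutions so counted are primitive and have norm at most $B$. If $\delta$ is small, Lemma 5.2 shows that they include all but $(2\varepsilon+o(1))B^2$ of the $2\mathcal N(B)$ such solutions. Let $B\to\infty$ and then $\delta\to0$. Every limit point of $2\mathcal N(B)/B^2$ lies within $2\varepsilon$ of
\begin{equation*}
\prod_{p>P}\mu_p(V_p^*)\sum_{\psi\in\Xi}\sigma_\infty(\psi)\prod_{p\leqslant P}\sigma_p(\psi).
\end{equation*}
This tends to $2c$ as $P\to\infty$, which proves the asymptotic formula.

Suppose that $z=(x,y)$ is a primitive solution. Then $F(y)\neq0$, and we may enlarge $S$ so that $y$ is $S$-primitive. For large $t$ we have $z/t\in\mathcal R_\delta$ for some $\delta>0$, and $\kappa_\psi(z/t)=1$ for all $\psi\in\Xi$ by Lemma 5.1. Theorem 2.2, with $\Phi\geqslant0$ supported near this point, gives $c>0$. The last assertion of Theorem 1 also follows from Lemma 5.1. \qed

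\section{Ideals whose norm is a value of $F$}
In this section we prove Theorem 2.1. Let $\rho(d)$ be the number of zeros $\alpha$ of $F$ in $\mathbb P^1(\Z/d\Z)$. Each zero gives a \textit{lattice of level $d$},
\begin{equation*}
\Lambda=\{y\in\Z^2:\ y_1\alpha_2\equiv y_2\alpha_1\ (\mathrm{mod}\ d)\}.
\end{equation*}
It has index $d$, and $d\mid F(y)$ on it. If $d\mid F(y)$ and $\gcd(y_1,y_2,d)=1$, then $y$ lies in exactly one such lattice. The function $\rho$ is multiplicative and $\rho(p^j)\ll1$. For $p\nmid\disc(F)$ the zeros lift uniquely, and $\rho(p^j)=\rho(p)$ is the number of primes of $L$ of norm $p$.

On the support of $w(y/B)$ we have $F(y)^\flat\asymp B^3$. Moreover an $S$-primitive $y$ in that support is a primitive vector times a bounded product of primes in $S$. We may therefore apply Lemma 4.1 to sums $\sum^*$ of functions of $F(y)^\flat$, taking $h(p^j)=1$ for $p\in S$. In particular, by (\ref{means}), the sum in Theorem 2.1 is $O(B^2\sup|w|)$ for $w$ supported in a fixed compact set.

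By the Stone--Weierstrass theorem we may now assume that $w(y)$ is $W_\infty(\ell(y_\infty))$ times the characteristic function of a residue class modulo $Q$. Here $W_\infty$ is a product of functions in $C_c^\infty(L_u^\times)$ over the infinite places $u$ of $L$, and $Q$ is composed of primes in $S$. Then $w$ is the restriction of $W\circ\ell$, where $W$ is a finite sum of pure tensors in $C_c^\infty(L_S^\times)$.

Put $Z=(\log B)^A$ and $D=B^2/Z$. We write $r(F(y)^\flat)=\sum_{de=F(y)^\flat}\lambda(d)$ and split our sum as $T_1+T_2+T_3$. The terms with $d\leqslant D$ form $T_1$, those with $e\leqslant B/Z$ form $T_2$, and the rest form $T_3$. For large $B$ the first two ranges are disjoint, and $B/Z<e\ll BZ$ in the third. Below, $d$, $e$ and $g$ are prime to $S$, and $C$ denotes constants independent of $A$. The first lemma follows Greaves [Gr] and Daniel [Da].

\begin{lemA}
We have $T_1=\mathfrak S_SB^2\int w\,dy+O(B^2Z^{-1/2}(\log B)^C)$.
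\end{lemA}

\begin{proof}
We sum over the lattices $\Lambda$ of level $d$ and detect $S$-primitivity by $\sum_{g\mid y}\mu(g)$, where $g\ll B$. We have $gy'\in\Lambda$ if and only if $y'$ lies in the lattice $\Lambda'\supset\Lambda$ of level $d'=d/(d,g)$. If $b$ is a shortest non-zero vector of $\Lambda'$, then
\begin{equation}
\sum_{y'\in\Lambda'}w(gy'/B)=\frac{B^2}{g^2d'}\int w\,dy+O\Big(\frac{B}{g|b|}\Big). \label{latt}
\end{equation}
For $B/g\gg|b|$ this follows by summing along lines parallel to $b$. Otherwise the sum is empty and the error term absorbs the main term, since $|b|^2\ll d'$.

Put $f=(d,g)$. Each $\Lambda'$ arises from at most $\rho(f)$ lattices $\Lambda$. Also $d'\mid F(b)\neq0$ and $|\lambda|\leqslant\tau$. By (\ref{divisor}), the errors in (\ref{latt}) contribute
\begin{equation*}
\ll B\log B\sum_{f\leqslant D}\frac{\tau(f)\rho(f)}f\sum_{0<|b|\ll\sqrt D}\frac{\tau(|F(b)|)^4}{|b|}\ll B\sqrt D(\log B)^C .
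\end{equation*}
Completing the sum over $g$ in the main term costs $O(B(\log B)^C)$, and leaves $B^2\int w\,dy$ times
\begin{equation}
\frac1{\zeta^S(2)}\sum_{d\leqslant D}\frac{\lambda(d)\rho(d)}d\prod_{p\mid d}\Big(1+\frac1p\Big)^{-1}. \label{series}
\end{equation}
The associated Dirichlet series is $\zeta_E(s)/\zeta_L(s)$ times an Euler product which converges absolutely for $\mathrm{Re}(s)>1/2$. Now $\zeta_E/\zeta_L$ is the $L$-function of a non-trivial cubic Hecke character of $L(\sqrt{\disc K})$. Its coefficients up to $t$ therefore sum to $O(t^{1-\eta})$ for some $\eta>0$. So (\ref{series}) converges as $D\to\infty$, with a power saving.

The series $\sum_p\lambda(p)\rho(p)/p$ converges by the prime ideal theorem, so the limit is given by its Euler product. The primitive $y\in\Z_p^2$ with $p^j\mid F(y)$ have measure $\rho(p)(1-p^{-1})p^{-j}$ for $j\geqslant1$. Hence the factor at $p$ is $s_p$, and it is positive because $\rho(p)<p+1$.
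\end{proof}

\begin{lemB}
We have $T_2\ll B^2Z^{-1/8}(\log B)^C$.
\end{lemB}

\begin{proof}
Let $\lambda_L(\mathfrak n)$ be the coefficients of $\zeta_E/\zeta_L$, extended by zero to fractional ideals of $\OO_{L,S}=\Z_S[\theta]$. If $\mathfrak p$ has norm $p$, then $\lambda_L(\mathfrak p^j)=\lambda(p^j)$. For $S$-primitive $y$ the ring $\OO_{L,S}/(\ell(y))$ is $\Z/F(y)^\flat\Z$. So the divisors $e$ of $F(y)^\flat$ correspond bijectively to the ideal divisors $\mathfrak e$ of $\ell(y)$, and only primes of degree one occur. Therefore
\begin{equation*}
T_2=\sum_g\mu(g)\sum_{\N\mathfrak e\leqslant B/Z}\ \sum_{0\neq y\in g\Z^2}W(\ell(y)/B)\,\lambda_L(\ell(y)\mathfrak e^{-1}).
\end{equation*}
For $g\leqslant Z^{1/4}$ we apply Lemma 4.3 to the group $\ell(g\Z^2)$. These terms contribute
\begin{equation*}
\ll Z^{1/4}\sum_{\N\mathfrak e\leqslant B/Z}\Big(\frac{B^3}{\N\mathfrak e}\Big)^{1/2}\ll B^2Z^{-1/4}.
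\end{equation*}
For $g>Z^{1/4}$ we bound the sum over $\mathfrak e$ by $\tau(|F(y)|)^{O(1)}$. By (\ref{divisor}) these terms contribute $\ll B^2(\log B)^C\sum_{g>Z^{1/4}}g^{-3/2}$, which is acceptable.
\end{proof}

\begin{lemC}
We have $T_3\ll_A B^2(\log B)^{-1/3}(\log\log B)^4$.
\end{lemC}

\begin{proof}
Taking absolute values gives
\begin{equation*}
|T_3|\leqslant\sum_{B/Z<e\ll BZ}\ \sum_{\Lambda\text{ of level }e}\ \sumstar_{y\in\Lambda}|w(y/B)\,\lambda(F(y)^\flat/e)| .
\end{equation*}
Let $b_1,b_2$ be a reduced basis of $\Lambda$, so that $|b_1|\leqslant|b_2|$ and $|b_1||b_2|\asymp e$. If $|b_2|>B^{9/10}$, then $|b_1|\ll B^{1/10}Z$. Since $e\mid F(b_1)$, there are $O(B^{1/5+\varepsilon})$ such lattices in all. Each contains $O(B^2/e+B)=O(BZ)$ points with $|y|\ll B$, so together they contribute $O(B^{6/5+\varepsilon})$.

For every other lattice, Lemma 4.1 and (\ref{means}) bound the inner sum by
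\begin{equation*}
O\big(B^2e^{-1}(\log\log B)^3(\log B)^{-1/3}\big).
\end{equation*}
Finally, $\rho(e)$ is at most the number of ideals of $L$ of norm $e$. Hence $\sum\rho(e)/e\ll\log Z$ over our range.
\end{proof}

Taking $A$ large, the three lemmas prove Theorem 2.1. \qed

\section{Some bounds for Hecke eigenvalues at values of $F$}

\subsection{An upper-bound sieve}
The next lemma is a variant of the bounds of Nair [Na] and of de la Bret\`eche and Browning [B-B]. We need it on lattices, so we include the proof, which is that of Erd\H os [Er] and Shiu [Sh].

\begin{lemD}
Let $h$ be multiplicative with $0\leqslant h\leqslant\tau^k$. Let $\mathcal D$ be a disc of radius $B\geqslant2$ contained in $|y|\leqslant B^2$. Let $\Lambda$ be a lattice of level $e$ with a basis of vectors of length at most $B^{9/10}$. Then
\begin{equation*}
\sum_{\substack{y\in\Lambda\cap\mathcal D\\ \gcd(y_1,y_2)=1}}h\Big(\frac{|F(y)|}e\Big)\ll_k\frac{B^2}e\Big(\frac e{\varphi(e)}\Big)^3\exp\Big(\sum_{p\leqslant B}\frac{\rho(p)(h(p)-1)}p\Big).
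\end{equation*}
\end{lemD}

\begin{proof}
Let $B$ be large and put $U=B^{1/100}$. For $j\leqslant U^4$, each coset of $j\Lambda$ has $\pi B^2(ej^2)^{-1}(1+O(U^{-6}))$ points in $\mathcal D$. Write $n=|F(y)|/e$ and let $a\leqslant U^2$. The primitive $y\in\Lambda$ with $a\mid n$ lie in $O(\rho(a))$ lattices of level $ea$, so $\mathcal D$ contains $O(\rho(a)B^2/(ea))$ of them.

On each of these lattices, and for $p\nmid6ea\disc(F)$, the condition $p\mid F(y)$ has density $\rho(p)/p+O(p^{-2})$. Apply Selberg's sieve with moduli up to $U^2$. For $Y\leqslant U$, the number of our $y$ for which $a\mid n$ and $n/a$ has no prime factor up to $Y$ is
\begin{equation}
\ll\frac{\rho(a)B^2}{ea}\Big(\frac{ea}{\varphi(ea)}\Big)^3\exp\Big(-\sum_{p\leqslant Y}\frac{\rho(p)}p\Big). \label{selberg}
\end{equation}

List the prime powers exactly dividing $n$ in increasing order of the primes. Write $n=ab$, where $a$ is the longest initial product not exceeding $U^2$. Let $q$ be the least prime factor of $b$, with $q=\infty$ if $b=1$. Put $f(a)=\rho(a)h(a)(a/\varphi(a))^3$, and let $c_0$ be a large constant depending on $k$. There are four cases.

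(i) $q>U$. Then $h(b)\ll1$. We use (\ref{selberg}) with $Y=U$, together with $\sum_{a\leqslant U^2}f(a)/a\ll\exp(\sum_{p\leqslant B}\rho(p)h(p)/p)$. This gives the stated bound.

(ii) $q\leqslant U$ and $a\leqslant U$. Then $q^i\mid n$ for some $i\geqslant2$ with $U<q^i\leqslant U^2$. This happens for $O(B^2e^{-1}U^{-1/2})$ points. Since $h(n)\ll B^\varepsilon$, their contribution is negligible.

(iii) $q\leqslant\exp(4c_0)$ and $a>U$. There are $(\log B)^{O(1)}$ possible $a$, and each occurs for $O(B^{2+\varepsilon}e^{-1}U^{-1})$ points. This is again negligible.

(iv) $\exp(4c_0)<q\leqslant U$ and $a>U$. Choose the integer $j\geqslant1$ with $U^{1/(j+1)}<q\leqslant U^{1/j}$. Then $b$ has $O(j)$ prime factors, so $h(b)\leqslant c_1^j$ with $c_1$ independent of $c_0$. Rankin's trick with the exponent $c_0j/\log U\leqslant1/4$ gives
\begin{equation*}
\sum_{\substack{a>U\\ p\mid a\Rightarrow p\leqslant U^{1/j}}}\frac{f(a)}a\ll_{c_0}\exp\Big(-c_0j+\sum_{p\leqslant B}\frac{\rho(p)h(p)}p\Big).
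\end{equation*}
We use (\ref{selberg}) with $Y=U^{1/(j+1)}$. The contribution of each $j$ is the stated bound times $O(j^3c_1^j\exp(-c_0j))$, which is summable if $c_0$ is large.
\end{proof}

Take $e=1$ and remove the common factor of $y_1$ and $y_2$. For all $g\geqslant1$ and $Y\geqslant1$ we obtain
\begin{equation}
\sum_{0<|y|\leqslant Y,\ g\mid y}\tau(|F(y)|)^k\ll_k g^{-3/2}Y^2(\log2Y)^{O_k(1)}. \label{divisor}
\end{equation}

\subsection{Savings from absolute values}
At an unramified prime, $\lambda(p)=r(p)-1$ equals $2$, $0$ or $-1$ according as the Frobenius in $S_3$ has order $1$, $2$ or $3$. Chebotarev's theorem for $ML/L$ gives these cases the densities $1/6$, $1/2$ and $1/3$ among the primes of $L$. Hence
\begin{equation}
\sum_{p\leqslant B}\frac{\rho(p)(r(p)-1)}p=O(1),\qquad
\sum_{p\leqslant B}\frac{\rho(p)(|\lambda(p)|-1)}p=-\frac13\log\log B+O(1). \label{means}
\end{equation}
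There is also a saving for the functions $r_\psi$ of \S2.2.

\begin{lemE}
If $\psi$ is unramified outside $S$ and is not special, then for $w\in C_c(\mathcal U)$,
\begin{equation*}
\sumstar_y|w(y/B)\,r_\psi(F(y)^\flat)|=o(B^2).
\end{equation*}
\end{lemE}

\begin{proof}
The function $r_\psi$ is multiplicative and $|r_\psi|\leqslant r$. By Lemma 4.1 and (\ref{means}) it suffices to show that $\sum_p\rho(p)(r(p)-|r_\psi(p)|)/p$ diverges.

View Hecke characters as characters of Weil groups, and let $R=\Ind_K^\Q\psi$. Since $K\otimes L=E$, the restriction of $R$ to $L$ is $R_L=\Ind_E^L(\psi\circ\N_{E/K})$. As $\psi$ is not special, Frobenius reciprocity shows that $R_L$ contains no character. Being unitary of dimension three, it is irreducible. Since $E\otimes_LE=E\times ML$, Mackey's formula gives
\begin{equation*}
R_L\otimes\overline{R_L}=\Ind_E^L1\oplus\Ind_{ML}^L\eta
\end{equation*}
for a Hecke character $\eta$ of $ML$. Schur's lemma shows that $\eta\neq1$. Take traces at the primes of $L$ of degree one, and subtract from the same identity for $\psi=1$. We obtain
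\begin{equation*}
\sum_{p\notin S}\frac{\rho(p)(r(p)^2-|r_\psi(p)|^2)}p=\sum_{\mathfrak P}\frac{1-\mathrm{Re}\,\eta(\mathfrak P)}{\N\mathfrak P},
\end{equation*}
where $\mathfrak P$ runs over the primes of $ML$ of degree one outside $S$. The right side diverges, since $L(s,\eta)$ has no pole at $s=1$. As $r(p)+|r_\psi(p)|\leqslant6$, the lemma follows.
\end{proof}

\subsection{Cancellation over additive subgroups}
The following is Wilton's bound [Wi] over $L$, with the dependence on an ideal made explicit.

\begin{lemF}
Let $W$ be a pure tensor in $C_c^\infty(L_S^\times)$. Uniformly for $B\geqslant1$, non-zero ideals $\mathfrak e$ of $\OO_{L,S}$ and additive subgroups $\Gamma\subset L$, we have
\begin{equation*}
\sum_{0\neq\gamma\in\Gamma}W(\gamma/B)\,\lambda_L(\gamma\mathfrak e^{-1})\ll_W\Big(\frac{B^3}{\N\mathfrak e}\Big)^{1/2}.
\end{equation*}
\end{lemF}

\begin{proof}
The function $\zeta_E/\zeta_L$ is the Artin $L$-function of the irreducible two-dimensional representation of $\mathrm{Gal}(ML/L)$, which is dihedral. By [J-L, \S12] it is the $L$-function of a unitary cuspidal representation $\pi$ of $\mathrm{GL}_2(\mathbb A_L)$, unramified outside $S$. At every place $u$, the Kirillov model of the smooth vectors of $\pi_u$ contains $C_c^\infty(L_u^\times)$. See [J-L, \S2] for finite $u$ and [J-S, \S3] for infinite $u$.

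Choose the smooth vector $\phi\in\pi$ whose Kirillov function is $|t|_S^{1/2}W(t)$ above $S$, and which is the normalized spherical vector elsewhere. It is a fixed cusp form, so it is bounded. Let $t$ be an idele which equals $1/B$ at infinity, equals $1$ at the finite places above $S$, and generates $\mathfrak e^{-1}$ outside $S$. Then $|t|=\N\mathfrak e/B^3$. With $\mathbf e$ the standard character of $\mathbb A_L/L$, the Fourier expansion of $\phi$ reads
\begin{equation*}
\phi\begin{pmatrix}t&\beta\\0&1\end{pmatrix}=|t|^{1/2}\sum_{\gamma\in L^\times}W(\gamma/B)\,\lambda_L(\gamma\mathfrak e^{-1})\,\mathbf e(\gamma\beta).
\end{equation*}
The sum is finite. Averaging $\beta$ over the annihilator of $\Gamma$ in the compact group $\mathbb A_L/L$ restricts it to $\gamma\in\Gamma$, and the lemma follows.
\end{proof}

\section{Technical Lemmata}
Two facts used in \S2 remain to be proved. The first describes the special characters. The second bounds the solutions which were discarded in \S2.3.

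\subsection{The special characters}
\begin{lemG}
The group $\Xi$ has order $1$ or $3$, and is trivial unless $\disc(K)\disc(F)$ is a square. If $\psi$ and $\xi$ satisfy \textnormal{(\ref{special})}, then $\psi_\infty(t)=\xi_\infty(t)$ for real $t>0$. If moreover $\psi$ is unramified above a prime $p\notin S$, then
\begin{equation*}
\psi_p(x)=\xi_p(\ell(y))
\end{equation*}
for all $x\in\OO_K\otimes\Z_p$ and $y\in\Z_p^2\setminus p\Z_p^2$ with $|\N x|_p=|F(y)|_p\neq0$.
\end{lemG}

\begin{proof}
Let $\Omega$ be the Galois closure of $E$, and let $k_0=\Q(\sqrt{\disc K},\sqrt{\disc F})$. The group $\mathrm{Gal}(\Omega/\Q)\subset S_3\times S_3$ has order divisible by $9$. So $J=\mathrm{Gal}(\Omega/k_0)$ is $A_3\times A_3$.

Write $\mathcal W_k$ for the Weil group of a field $k$. Let $\psi$ be special and let $R=\Ind_K^\Q\psi$. The characters $\psi$ and $\xi$ agree on $\mathcal W_\Omega$. This common character is invariant under conjugation by $\mathcal W_K$ and by $\mathcal W_L$, hence by $\mathcal W_\Q$. Thus $R$ is scalar on $\mathcal W_\Omega$. For $j_1,j_2\in J$ with lifts $\tilde\jmath_1,\tilde\jmath_2\in\mathcal W_{k_0}$, the commutator
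\begin{equation*}
b_\psi(j_1,j_2)=[R(\tilde\jmath_1),R(\tilde\jmath_2)]=\psi([\tilde\jmath_1,\tilde\jmath_2])
\end{equation*}
is therefore a scalar. It defines an alternating bicharacter of $J$, invariant under $\mathrm{Gal}(\Omega/\Q)$, and $\psi\mapsto b_\psi$ is a homomorphism. The alternating bicharacters form a group of order $3$. The Galois group acts on it by the product of the two sign characters. Hence $b_\psi=1$ unless these characters agree, that is, unless $\disc(K)\disc(F)$ is a square.

Clearly $b_\psi=1$ for $\psi=\chi\circ\N$. Conversely, suppose that $b_\psi=1$, so that $R(\mathcal W_{k_0})$ is abelian. If $R$ were irreducible, the number of isotypic components of its restriction to $\mathcal W_{k_0}$ would divide both $3$ and $4$. That restriction would then be scalar, and the image of $R$ would span a space of dimension at most $4$, contrary to Burnside's theorem. So $R$ contains a character $\chi$, and $\psi=\chi\circ\N$ by Frobenius reciprocity. This proves the first assertion.

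It follows that $\psi^3=\chi\circ\N$ and $\xi^3=\chi\circ\N_{L/\Q}$ for some $\chi$. Thus $\psi_\infty/\xi_\infty$ has order dividing $3$ on the connected group $\R_{>0}$, and so is trivial there.

For the last assertion, $\xi$ is unramified above $p$ because $\psi$ and $E/L$ are. If $p\nmid F(y)$, both sides equal $1$. Otherwise $\ell(y)$ is divisible by just one prime $\mathfrak p$ above $p$. We have $L_{\mathfrak p}=\Q_p$ and $v_{\mathfrak p}(\ell(y))=v_p(F(y))$. Consider the idele of $E$ which equals $x$ in $E\otimes_LL_{\mathfrak p}=K\otimes\Q_p$ and $1$ elsewhere. Its norm to $K$ is $x$, placed above $p$. Its norm to $L$ is $\N x$, placed at $\mathfrak p$, and this differs by a unit from $\ell(y)$, placed above $p$. Now apply (\ref{special}).
\end{proof}

\subsection{Degenerate solutions have small contribution}
\begin{lemH}
Let $\varepsilon>0$, and consider the solutions $z\in\Z^5$ of \textnormal{(\ref{X})} with $0<\|z\|\leqslant B$. There is a $G$ such that at most $\varepsilon B^2$ of them have $\gcd(y_1,y_2)>G$. Given also $S$, there is a $\delta>0$ such that at most $(\varepsilon+o(1))B^2$ of them have $|F(y/B)|_v<\delta$ for some $v\in S$.
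\end{lemH}

\begin{proof}
If $\N x=n\neq0$ and $|x|\ll B$, then each conjugate of $x$ lies between constant multiples of $|n|B^{-2}$ and $B$ in absolute value. The unit rank is at most two, so there are $O(r(|n|)\log^2(c_2B^3/|n|))$ such $x$, where $c_2$ is a large constant.

Write $y=gy'$ with $y'$ primitive, and put $Y=B/g$. Let $h_g$ be the multiplicative function which equals $\tau^2$ at powers of primes dividing $g$, and equals $r$ at other prime powers. Then $r(|F(y)|)\leqslant\tau(g)^6h_g(|F(y')|)$. By (\ref{means}), the exponential in Lemma 4.1 is $\ll\tau(g)^{O(1)}$ for $h=h_g$.

Let $0<\eta\ll1$. The $y'$ with $|y'|\ll Y$ and $|F(y')|\leqslant\eta Y^3$ lie within $O(\eta^{1/3}Y)$ of the real zero set of $F$. They are covered by $O(\eta^{-1/3})$ discs of radius $\eta^{1/3}Y$. For $\eta\geqslant1/Y$ and $Y$ large, Lemma 4.1 bounds the sum of $h_g(|F(y')|)$ over them by $O(\tau(g)^{O(1)}\eta^{1/3}Y^2)$. There are $O(Y^{5/3})$ points with $|F(y')|\leqslant Y^2$, and for these the divisor bound suffices. Summing over dyadic $\eta$, the number of solutions with a given $g$ and with $|F(y)|\leqslant\delta_0B^3$, where $\delta_0\ll1$, is
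\begin{equation}
\ll\tau(g)^{O(1)}\big(\delta_0^{1/4}(B/g)^2+(B/g)^{7/4}\big). \label{tail}
\end{equation}
This also holds, trivially, when $Y$ is bounded. Taking $\delta_0$ to be a large constant and summing over $G<g\ll B$ proves the first assertion. Taking $\delta_0$ small and summing over all $g$ proves the second for $v=\infty$.

For $v=p$ we may now assume that $g\leqslant G$ and $|F(y)|>\delta_0B^3$, with $G$ and $\delta_0$ fixed. Given $j$, if $\delta$ is small enough then $|F(y)|_p<\delta$ implies $p^j\mid F(y')$. In that case $r(|F(y)|)\ll_Gj^2h_{gp}(|F(y')|/p^j)$. Lemma 4.1 with $e=p^j$ bounds the number of these solutions by $O_{G,\delta_0}(j^2p^{-j}B^2)$ for large $B$. Taking $j$ large completes the proof.
\end{proof}

\end{document}
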